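\documentclass[10pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[pdfborder={0 0 0}]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\GA}{\mathrm{GA}}
\newcommand{\EA}{\mathrm{EA}}
\newcommand{\TA}{\mathrm{TA}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\sh}{\mathrm{sh}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}

\title{Fibrewise linear automorphisms of affine space are tame}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
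We prove that in characteristic zero every matrix in $\GL_2(k[z_1,\ldots,z_m])$ defines a tame automorphism of affine $(m+2)$-space, although such a matrix need not be a product of elementary and diagonal ones. In particular Anick's automorphism of affine $4$-space is tame. So is the non-linearisable action of $S_3$ on $\C^4$, which settles the case left open by Lamy and Przytycki: their space $\mathbf X_4$ has no invariant CAT(0) metric.

We also show that tameness in dimension at least three is a local property over any domain containing $\Q$, and that in characteristic zero every automorphism of affine $3$-space that fixes a coordinate becomes tame after adding two variables.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $k$ is a field of characteristic zero. A polynomial automorphism of $k^n$ is \emph{tame} if it is a product of linear maps and \emph{elementary} maps, which add to one coordinate a polynomial in the others. Otherwise it is \emph{wild}. We write $\TA_n(k)$ for the group of tame automorphisms. Every automorphism of the plane is tame \cite{Jung}, whereas Shestakov~and~Umirbaev \cite{SU} showed that Nagata's automorphism of $k^3$ is wild. Nagata's example becomes tame as soon as a fourth variable is added \cite{Smith}, and so candidates for wild automorphisms of $k^4$ have been sought elsewhere.

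A natural source is linear algebra over polynomial rings. A matrix $M$ in $\GL_r(k[z_1,\ldots,z_m])$ defines the automorphism
\[
\varphi_M\colon k^m\times k^r\to k^m\times k^r,\qquad (z,X)\mapsto (z,M(z)X).
\]
This is tame if $r\neq 2$ or $m\leq 1$, because $M$ is then a product of elementary matrices and a constant diagonal matrix. For $r\geq 3$ this is a theorem of Suslin \cite{Suslin}. For $r=2$ there is no such factorisation in general, as Cohn \cite{Cohn} showed with the matrix
\begin{equation}\label{eq:cohn}
C(a,b)=\begin{pmatrix}1+ab&b^2\\-a^2&1-ab\end{pmatrix}.
\end{equation}
The corresponding automorphism
\[
(a,b,x,y)\mapsto\bigl(a,\ b,\ x+b(ax+by),\ y-a(ax+by)\bigr)
\]
is usually attributed to Anick, and has been a standard candidate for a wild automorphism of $k^4$, see \cite{vdE}. (It should not be confused with Anick's automorphism of a free associative algebra, which is wild \cite{Umirbaev}.) We show the following.

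\begin{thm}\label{thm:main}
For every $m$ and every $M\in\GL_2(k[z_1,\ldots,z_m])$ the automorphism $\varphi_M$ of $k^{m+2}$ is tame. In particular Anick's automorphism is tame.
\end{thm}

Berson,~van~den~Essen~and~Wright \cite[Section~2]{BEW} raised the question whether an automorphism that is tame over a polynomial ring $R[z_1,\ldots,z_m]$ must be tame over $R$. The difficulty is precisely the maps $\varphi_M$. Together with Suslin's theorem, Theorem~\ref{thm:main} answers the question positively when $R$ is a field of characteristic zero.

Our first application concerns CAT(0) spaces. Lamy~and~Przytycki \cite{LP} constructed a space of valuations $\mathbf X_n$ on which $\TA_n(k)$ acts by isometries. They proved that $\mathbf X_3$ is CAT(0), and deduced that every finite subgroup of $\TA_3(k)$ is \emph{linearisable}, i.e.\ conjugate to a linear group by a polynomial automorphism. They also observed that over $\C$ both statements fail for $n\geq 5$, by applying Suslin's theorem to the non-linearisable action of $S_3$ on $\C^4$ due to Freudenburg~and~Moser-Jauslin \cite{FMJ}. They suspected that this action is not itself tame, and left the case $n=4$ open. In fact the action is tame, and we obtain

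\begin{thm}\label{thm:cat}
The group $\TA_4(\C)$ contains a non-linearisable subgroup isomorphic to $S_3$, and it preserves no CAT(0) metric on $\mathbf X_4$. Consequently the finite subgroups of $\TA_n(\C)$ are all linearisable if and only if $n\leq 3$.
\end{thm}

Our second application concerns stable tameness. Berson,~van~den~Essen~and~Wright \cite{BEW} proved that an automorphism of $k^3$ that fixes a coordinate becomes tame after adding three variables. One of the three serves only to apply Suslin's theorem, and we can dispense with it.

\begin{thm}\label{thm:two}
If $\varphi$ is an automorphism of $k^3$ that fixes a coordinate then $\varphi\times\id$ is a tame automorphism of $k^5$.
\end{thm}

The main tool is a local--global principle, which may be of independent interest.

\begin{thm}\label{thm:local}
Let $R$ be a domain containing $\Q$ and let $n\geq 3$. If an automorphism of affine $n$-space over $R$ is tame over $R_\m$ for every maximal ideal $\m$, then it is tame over $R$.
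\end{thm}

It was known that a locally tame automorphism is \emph{stably} tame \cite{BEW}. For $n=2$, Berson,~Dubouloz,~Furter~and~Maubach \cite{BDFM} showed that the analogous statement holds exactly when every $2$-generated locally free $R$-module of rank one is free. Our proof follows the patching method of Quillen \cite{Quillen} and Suslin \cite{Suslin}. The new ingredient is Lemma~\ref{lem:shear}, which requires no extra variable.

We sketch the proof of Theorem~\ref{thm:main} at the start of Section~\ref{sec:all}. The case of Cohn's matrix is a short identity, obtained by applying Smith's commutator trick \cite{Smith} twice. Most of the work lies in passing from this one matrix to all the others.

We remark that the proofs make essential use of characteristic zero, and that we do not treat the question of \cite{BEW} over more general rings. Nor do we decide whether one new variable suffices in Theorem~\ref{thm:two}.

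\section{Tameness is a local property}\label{sec:local}

In this section we show the following, which is a more precise form of Theorem~\ref{thm:local}. The notation is explained below.

\begin{thm}\label{thm:lg}
Let $R$ be a domain containing $\Q$ and let $n\geq 3$. Suppose that $\varphi\in\GA_n(R)$ fixes the origin and is tame over $R_\m$ for every maximal ideal $\m$. Then $\varphi\in\EA_n(R)\cdot D\varphi(0)$.
\end{thm}

\subsection{Some background}

All rings are commutative and contain $\Q$. We write $\GA_n(R)$ for the group, under composition, of invertible polynomial maps in the variables $X=(X_1,\ldots,X_n)$ with coefficients in $R$, and $D\varphi$ for the Jacobian matrix of $\varphi$. The subgroup generated by the elementary maps is $\EA_n(R)$. It contains the translations and the group $\E_n(R)$ generated by elementary matrices. An automorphism is \emph{tame over $R$} if it lies in the group generated by $\EA_n(R)$ and $\GL_n(R)$. By treating $z$ as a coordinate we have $\EA_n(R[z])\subset\EA_{n+1}(R)$.

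Invertible diagonal matrices normalise $\EA_n(R)$, and those of determinant one belong to it. If $R$ is local, or a finite product of local rings, then $\GL_n(R)$ is generated by elementary and diagonal matrices. Over such a ring a tame automorphism with Jacobian determinant one therefore lies in $\EA_n(R)$. Similarly, if $R$ contains $k$ then $\GL_n(k)$ normalises $\EA_n(R)$.

We use \emph{Suslin's theorem} \cite{Suslin} in the following form: $\SL_n(R)=\E_n(R)$ whenever $n\geq 3$ and $R$ is a polynomial ring over a field. Combining it with Theorem~\ref{thm:lg} we have

\begin{cor}\label{cor:lg}
Let $R$ be a polynomial ring over $k$ and let $n\geq 3$. If $\varphi\in\GA_n(R)$ lies in $\EA_n(R_\m)$ for every maximal ideal $\m$, then $\varphi\in\EA_n(R)$. \hfill$\square$
\end{cor}

\subsection{Conjugating shears}

\begin{defn}
Let $S$ be a ring, let $v\in\Q^n$ be non-zero, and let $h\in S[X]$ be invariant under the translations $X\mapsto X+sv$, where $s$ is an indeterminate. The \emph{shear} $\sh(v,h)$ is the automorphism $X\mapsto X+h(X)v$. It is \emph{simple} if $h=c\ell^d$, where $c\in S$, $d\geq 0$, and $\ell$ is a linear form over $\Q$ with $\ell(v)=0$. For an ideal $I\subset S$ we write $F(I)$ for the group generated by the shears with $h\in I[X]$.
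\end{defn}

A shear is a $\GL_n(\Q)$-conjugate of an elementary map, so $F(S)=\EA_n(S)$. Shears are additive in $h$, and every polynomial over $\Q$ is a linear combination of powers of linear forms. Hence $F(I)$ is generated by the simple shears with $c\in I$. Note also that if $\psi\in\GA_n(S)$ commutes with the translations along $v$ then
\begin{equation}\label{eq:conj}
\psi\,\sh(v,h)\,\psi^{-1}=\sh(v,h\circ\psi^{-1}).
\end{equation}

The next lemma should be compared with the commutator formulas in \cite[Section~3]{BEW}, which use an added variable. The point is that a simple shear involves only one direction and one linear form, so that in dimension at least three there is always a direction to spare.

\begin{lem}\label{lem:shear}
Let $n\geq 3$ and let $\gamma$ be a simple shear over $S$. Then $\gamma F(I^2)\gamma^{-1}\subset F(I)$ for every ideal $I$.
\end{lem}

\begin{proof}
Write $\gamma=\sh(v,c\ell^d)$, and let $\varepsilon=\sh(v',c'\ell'^{\,e})$ be a simple shear with $c'\in I$. There are two cases in which we see at once that $\gamma\varepsilon\gamma^{-1}\in F(I)$.
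\begin{enumerate}
\item[(a)] If $\ell(v')=0$ then $\gamma$ commutes with the translations along $v'$, and we apply \eqref{eq:conj}.
\item[(b)] If $\ell'(v)=0$ then $\varepsilon$ commutes with the translations along $v$, so by \eqref{eq:conj}
\[
\gamma\varepsilon\gamma^{-1}\varepsilon^{-1}=\sh\bigl(v,\ c(\ell^d-\ell^d\circ\varepsilon^{-1})\bigr).
\]
This lies in $F(I)$ because $\varepsilon$ is the identity modulo $I$.
\end{enumerate}
It remains to treat the case where $\ell(v')\neq 0$, $\ell'(v)\neq 0$, and $c'=c_1c_2$ with $c_1,c_2\in I$. As $n\geq 3$ there is a non-zero $v''\in\Q^n$ with $\ell(v'')=\ell'(v'')=0$. Evaluating $\ell$ and $\ell'$ shows that $v,v',v''$ are linearly independent, so there is a linear form $\mu$ with $\mu(v)=\mu(v')=0$ and $\mu(v'')=1$. Set
\[
\alpha=\sh(v',c_1\mu),\qquad \beta=\sh(v'',c_2\ell'^{\,e}).
\]
By \eqref{eq:conj} we have $\beta\alpha^{-1}\beta^{-1}=\sh(v',-c_1\mu+c_1c_2\ell'^{\,e})$, and so $\varepsilon=\alpha\beta\alpha^{-1}\beta^{-1}$. Case (b) applies to $\alpha$ and case (a) applies to $\beta$.
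\end{proof}

\begin{lem}\label{lem:dilate}
Let $R$ be a domain, $0\neq f\in R$, and $n\geq 3$. If $\theta(T)\in\EA_n(R_f[T])$ and $\theta(0)=\id$, then $\theta(f^NT)\in\EA_n(R[T])$ for some $N\geq 0$.
\end{lem}

\begin{proof}
Write $\theta$ as a product of elementary maps, and split each of these into its value at $T=0$ and a map in $F(TR_f[T])$. The product of the values at $T=0$ is the identity. Therefore
\[
\theta(T)=\prod_j\gamma_j\,\varepsilon_j(T)\,\gamma_j^{-1},\qquad\gamma_j\in\EA_n(R_f),\quad\varepsilon_j(T)\in F(TR_f[T]).
\]
Choose $L$ such that each $\gamma_j$ is a product of at most $L$ simple shears, and let $S=R_f[T,U]$. We have $\varepsilon_j(U^{2^L}T)\in F(U^{2^L}S)$. Applying Lemma~\ref{lem:shear} at most $L$ times gives $\theta(U^{2^L}T)\in F(US)$. This is a finite product of shears whose coefficients are divisible by $U$. On substituting a large power of $f$ for $U$, all of these coefficients lie in $R[T]$.
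\end{proof}

\subsection{Proof of Theorem~\ref{thm:lg}}

\begin{proof}[Proof of Theorem~\ref{thm:lg}]
Replacing $\varphi$ by $\varphi\circ D\varphi(0)^{-1}$ we may assume that $D\varphi(0)$ is the identity. As $R$ is a domain the Jacobian determinant is constant, so it equals one, and $\varphi\in\EA_n(R_\m)$ for each $\m$. Set
\[
\theta(T)(X)=T^{-1}\varphi(TX).
\]
Then $\theta(T)\in\GA_n(R[T])$, $\theta(0)=\id$ and $\theta(1)=\varphi$.

Fix $\m$ and write $\varphi=\varepsilon_s\cdots\varepsilon_1$ with each $\varepsilon_j$ elementary over $R_\m$. Let $P_0=0$ and $P_j=\varepsilon_j(P_{j-1})$, so that $P_s=0$. Replacing $\varepsilon_j$ by $X\mapsto\varepsilon_j(X+P_{j-1})-P_j$, we may assume that each $\varepsilon_j$ fixes the origin. Then each $T^{-1}\varepsilon_j(TX)$ is elementary over $R_\m[T]$. Hence $\theta(T)\in\EA_n(R_f[T])$ for some $f\notin\m$.

Now we use Quillen's argument. Consider
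\[
J=\{c\in R:\ \theta(T+cU)\theta(T)^{-1}\in\EA_n(R[T,U])\}.
\]
The substitutions $U\mapsto c'U$ and $T\mapsto T+c'U$ show that $J$ is an ideal. By Lemma~\ref{lem:dilate}, applied over $R[T]$ with the variable $U$, it contains a power of $f$. Thus $J$ lies in no maximal ideal, and $1\in J$. Setting $T=0$ and $U=1$ gives $\varphi\in\EA_n(R)$.
\end{proof}

We will need one more consequence of Lemma~\ref{lem:dilate}.

\begin{lem}\label{lem:approx}
Let $R$ be a domain, let $t,g\in R$ be non-zero with $tR+gR=R$, and let $n\geq 3$. Given $\gamma\in\EA_n(R_g)$ and $\psi\in\EA_n(R_{gt})$ there is $\gamma_*\in\EA_n(R)$ such that
\[
\psi^{-1}\gamma_*^{-1}\gamma\psi\in\EA_n(R_g).
\]
\end{lem}

\begin{proof}
Write $\gamma$ as a product of elementary maps, and let $c\in R_g^s$ be the list of their coefficients. For any other list $c'$ let $\Gamma(c')$ be the same product with $c'$ in place of $c$. Take indeterminates $Y=(Y_1,\ldots,Y_s)$ and set
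\[
\theta(T)=\psi^{-1}\,\Gamma(c+TY)^{-1}\,\Gamma(c)\,\psi\in\EA_n(R_{gt}[Y][T]).
\]
By Lemma~\ref{lem:dilate} over $R_g[Y]$ there is $N$ with $\theta(t^NT)\in\EA_n(R_g[Y,T])$. Since $g$ is invertible modulo $t^N$ we have $R_g=R+t^NR_g$, so there is $y\in R_g^s$ with $c+t^Ny\in R^s$. We take $\gamma_*=\Gamma(c+t^Ny)$, and specialise to $T=1$ and $Y=y$.
\end{proof}

\section{Non-elementary matrices that give tame automorphisms}\label{sec:cohn}

In this section we treat Cohn's matrix, and then two families of matrices that locally resemble it.

For $M\in\GL_2(R[b])$ we write $\varphi_M\in\GA_3(R)$ for the map that fixes $b$ and multiplies the column $(x,y)$ by $M$. The assignment $M\mapsto\varphi_M$ is a homomorphism and sends $\E_2(R[b])$ into $\EA_3(R)$. Two matrices in $\SL_2$ with the same first column differ by an elementary matrix on the right, and a matrix in $\SL_2$ with an invertible entry lies in $\E_2$. For $M\in\SL_2(R[b])$, the property $\varphi_M\in\EA_3(R)$ therefore depends only on the first column of $M$. It is unaffected by elementary operations on that column. By the remarks on diagonal matrices above, it is also unaffected by multiplying either entry of the column by a unit of $R$.

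\subsection{Cohn's matrix}

\begin{prop}\label{prop:cohn}
Let $\tau\in R$ and let $C=C(\tau,b)$ be as in \eqref{eq:cohn}. Then $\varphi_C\in\EA_3(R)$.
\end{prop}

\begin{proof}
Set $\Delta=\tau x+by$, so that $\varphi_C$ sends $x$ to $x+b\Delta$ and $y$ to $y-\tau\Delta$. We make the rational change of coordinates $b=s_1+s_2$ and $y=s_1-s_2$. Then $\Delta=\tau x+s_1^2-s_2^2$. Consider the flows
\begin{align*}
\alpha_h(s_1,s_2,x)&=(s_1-\tau h,\ s_2,\ x+2s_1h-\tau h^2),\\
\beta_h(s_1,s_2,x)&=(s_1,\ s_2+\tau h,\ x+2s_2h+\tau h^2).
\end{align*}
The first preserves $s_2$ and $\tau x+s_1^2$, and the second preserves $s_1$ and $\tau x-s_2^2$. In particular both preserve $\Delta$. For $h$ we may substitute any polynomial that is preserved by the flow in question, and the result is additive in $h$. Direct substitution gives
\[
\varphi_C=\alpha_{\Delta/2}\,\beta_{\Delta/2}.
\]

If $h\in R[s_2]$ then $\alpha_h$ is a product of two elementary maps. Next let $h_0=(\tau x+s_1^2)/2$. This does not involve $s_2$, so the map $\eta$ that adds $h_0$ to $s_2$ is elementary. We have Smith's identity \cite{Smith}
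\[
\alpha_{h_0}=\alpha_{-s_2}\,\eta^{-1}\,\alpha_{s_2}\,\eta.
\]
Indeed the right-hand side flows for time $s_2+h_0$, restores the value of $s_2$, and then flows for time $-s_2$. Hence $\alpha_{\Delta/2}=\alpha_{h_0}\alpha_{-s_2^2/2}$ lies in $\EA_3(R)$. The same argument applies to $\beta_{\Delta/2}$, with $s_1$ in place of $s_2$ and $h_0=(\tau x-s_2^2)/2$.
\end{proof}

Taking $R=k[a]$ and $\tau=a$ shows that Anick's automorphism is tame. Exchanging the columns of $C$ (with a sign) shows that $\varphi_M\in\EA_3(R)$ whenever $M\in\SL_2(R[b])$ has first column $(b^2,1-\tau b)$.

\begin{lem}\label{lem:quadratic}
Let $O$ be a local ring. If the top left entry of $M\in\SL_2(O[b])$ is monic of degree at most $2$, then $\varphi_M\in\EA_3(O)$.
\end{lem}

\begin{proof}
Let $(p,q)$ be the first column. We may assume that $\deg q<\deg p$. If $\deg p\leq 1$ then $p$ or $q$ is a unit of $O$ and we are done. So let $\deg p=2$ and $q=q_0+q_1b$. If $q_1$ is a unit then dividing $p$ by $q$ leaves a constant remainder, which must be a unit, and again we are done.

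Otherwise, reducing modulo the maximal ideal shows that $q_0$ is a unit. We may then assume that $q=1-\tau b$ where $\tau$ is not a unit. There are $c_0,c_1\in O$ such that $p-(c_0+c_1b)q$ has no constant or linear term, and this polynomial equals $(1+c_1\tau)b^2$. As $1+c_1\tau$ is a unit we have reduced to the column $(b^2,1-\tau b)$.
\end{proof}

\subsection{Columns with double roots}

The proof of the next proposition exchanges the roles of two variables. We regard $b$ as a coefficient and $a$ as a coordinate, whereas the local models are known to be tame with $a$ as a coefficient and $b$ as a coordinate.

\begin{prop}\label{prop:double}
Let $A$ be a polynomial ring over $k$. Let $u=(b-\beta_1)\cdots(b-\beta_e)$, where $e\geq 2$ and the $\beta_j\in k$ are distinct. Let $w\in k[b]$ be coprime to $u$, and let $\rho\in A[a,b]$. Then $(u^2,\ w+u\rho)$ is the first column of a matrix $N\in\SL_2(A[a,b])$, and $\varphi_N\in\EA_4(A)$ in the coordinates $(a,b,x,y)$.
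\end{prop}

\begin{proof}
The matrix $N$ exists because $w+u\rho$ is invertible modulo $u$, and hence modulo $u^2$. Set $R=A[b]$ and regard $\varphi_N$ as an element of $\GA_3(R)$ in the coordinates $(a,x,y)$. Write
\[
t_j=b-\beta_j,\qquad u_j=u/t_j,\qquad G_j=\EA_3(R_{u_j}).
\]

First we find the local models. Over $R_{u_j}[a]$ the matrix $\diag(u_j^{-2},u_j^2)N$ has first column $(t_j^2,\ u_j^2(w+u\rho))$. Modulo $t_j^2$ the second entry equals $c_j(1-\tau_jt_j)$, where $c_j=u_j(\beta_j)^2w(\beta_j)\in k^*$ and $\tau_j\in A[a]$. Choose $N_j\in\SL_2(A[a,b])$ with first column $(t_j^2,\ c_j(1-\tau_jt_j))$, and set $\psi_j=\varphi_{N_j}$. Then we have the following.
\begin{enumerate}
\item $\varphi_N\in G_j\psi_jG_j$, by the above.
\item $\psi_j\in\EA_4(A)$, by Proposition~\ref{prop:cohn} over the ring $A[a]$ with the variable $t_j$.
\item $\psi_j\in\EA_3(R_{t_j})$, because $t_j^2$ is a unit of $R_{t_j}$. In particular $\psi_j\in\EA_3(R_u)$, and $\psi_j\in G_i$ for every $i\neq j$.
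\end{enumerate}

Now we remove the local models one at a time. Write $\varphi_N=\gamma\psi_1\gamma'$ with $\gamma,\gamma'\in G_1$. By Lemma~\ref{lem:approx}, with $t=t_1$ and $g=u_1$, there is $\gamma_*\in\EA_3(R)$ such that
\[
(\gamma_*\psi_1)^{-1}\varphi_N=(\psi_1^{-1}\gamma_*^{-1}\gamma\psi_1)\,\gamma'\in G_1.
\]
The element $\gamma_*\psi_1$ lies in $\GA_3(R)\cap\EA_4(A)$, and also in $G_i$ for every $i\neq 1$. Multiplying on the left by its inverse therefore preserves both $G_i$ and $G_i\psi_iG_i$ for $i\neq 1$. Repeating this for $j=2,\ldots,e$ we obtain $\chi\in\GA_3(R)\cap\EA_4(A)$ such that $\chi^{-1}\varphi_N\in G_j$ for all $j$. The $u_j$ generate the unit ideal of $R$. So Corollary~\ref{cor:lg} gives $\chi^{-1}\varphi_N\in\EA_3(R)\subset\EA_4(A)$.
\end{proof}

\section{Every matrix gives a tame automorphism}\label{sec:all}

In this section we prove Theorem~\ref{thm:main}. Let us describe the strategy when $m=2$.

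The first column $(p_0,q_0)$ of $M$ determines a rational function $q_0/p_0$ of $b$, which we expand as a continued fraction at $b=\infty$. If this could be done with polynomial coefficients in $a$ then $M$ would be elementary. The expansion breaks down at those values of $a$ where the degree of a partial quotient jumps. Lemma~\ref{lem:quadratic} allows us to handle partial quotients of degree at most two, but those of $q_0/p_0$ may have any degree.

So we do not attempt to simplify $M$. Instead we \emph{prolong} its continued fraction until we reach a matrix $N$ of the kind in Proposition~\ref{prop:double}. The added tail $M^{-1}N$ depends on the free parameter $w$, and we show that partial quotients of degree three or more occur in the tail only in codimension two. For a general $w$ they are therefore absent for every value of $a$, and $M^{-1}N$ gives a tame automorphism by Theorem~\ref{thm:lg}.

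\subsection{Convergents}

The material in this subsection is the classical theory of Pad\'e approximants and orthogonal polynomials, see for example \cite{Chihara}. We include proofs because we work over a ring.

Let $S$ be a ring and let $f=\sum_{i\geq 1}\xi_ib^{-i}$ be a formal series with $\xi_i\in S$. For $g\in S[b]$ we write $L_f(g)$ for the coefficient of $b^{-1}$ in $gf$, so that $L_f(b^i)=\xi_{i+1}$. We say that $g$ and $h$ are \emph{orthogonal} if $L_f(gh)=0$. The \emph{Hankel determinant}
\[
H_i(f)=\det(\xi_{j+l-1})_{1\leq j,l\leq i}
\]
is the Gram determinant of the form $L_f(gh)$ on the polynomials of degree less than $i$.

\begin{defn}
A \emph{convergent of $f$ of degree $i\geq 1$} is a matrix in $\SL_2(S[b])$ whose first column $(p,q)$ has $p$ monic of degree $i$ and $f-q/p=O(b^{-2i-1})$.
\end{defn}

\begin{lem}\label{lem:pade}\leavevmode
\begin{enumerate}
\item The series $f$ has a convergent of degree $i$ if and only if $H_i(f)$ is a unit.
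\item If $M$ and $M'$ are convergents of degrees $i\leq i'$ then, after multiplication on the left by an elementary matrix, the top left entry of $M^{-1}M'$ is monic of degree $i'-i$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $p$ is monic of degree $i$ and $f-q/p=O(b^{-2i-1})$. Then $L_f(gh)=L_{1/p}(qgh)$ for $g$ and $h$ of degree less than $i$. The form $L_{1/p}(gh)$ descends to $S[b]/(p)$, and its Gram matrix is antitriangular with ones on the antidiagonal. So up to sign $H_i(f)$ is the determinant of multiplication by $q$ on $S[b]/(p)$. This is a unit if and only if $(p,q)$ is the first column of a matrix in $\SL_2(S[b])$.

To finish (1) we must find such $p$ and $q$ when $H_i(f)$ is a unit. In that case there is a monic $p$ of degree $i$ that is orthogonal to all polynomials of lower degree. If $q$ is the polynomial part of $pf$ then $pf-q=O(b^{-i-1})$, as required.

For (2) let $(p,q)$, $(p',q')$ and $(p'',q'')$ be the first columns of $M$, $M'$ and $M^{-1}M'$. After multiplying $M$ on the right by an elementary matrix, its top right entry $p^*$ has degree less than $i$. We have
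\[
q''=pq'-qp'=pp'\,(q'/p'-q/p),
\]
so $\deg q''<i'-i$. Since $p'=pp''+p^*q''$, it follows that $pp''$ is monic of degree $i'$.
\end{proof}

\begin{cor}\label{cor:mild}
Let $O$ be a local ring, and let $M$ and $N$ be convergents of a series $f$ over $O$ of degrees $d\leq D$. Suppose that whenever $d<i<D-1$ at least one of $H_i(f)$ and $H_{i+1}(f)$ is a unit. Then $\varphi_{M^{-1}N}\in\EA_3(O)$.
\end{cor}

\begin{proof}
By Lemma~\ref{lem:pade}(1) there is a sequence of convergents $M=M_0,M_1,\ldots,M_s=N$ whose degrees increase by at most $2$ at each step. Apply Lemmas~\ref{lem:pade}(2)~and~\ref{lem:quadratic} to each $M_j^{-1}M_{j+1}$.
\end{proof}

\subsection{A general tail has no large partial quotients}

\begin{prop}\label{prop:generic}
Let $\kappa$ be an algebraically closed field and $d\geq 1$. Let $p\in\kappa[b]$ be monic of degree $4d$, and let $f_0$ be a series over $\kappa$ with $H_d(f_0)\neq 0$. Write $W$ for the space of polynomials in $b$ of degree less than $2d$. Whenever $d<i<4d-1$ the set
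\[
\{w\in W:\ H_i(f_0+w/p)=H_{i+1}(f_0+w/p)=0\}
\]
is empty or has codimension at least two in $W$.
\end{prop}

\begin{proof}
Write $f=f_0+w/p=\sum\xi_lb^{-l}$. Since $w/p=O(b^{-2d-1})$, the coefficients $\xi_1,\ldots,\xi_{2d}$ do not depend on $w$, and so $H_d(f)\neq 0$. The next coefficients $\xi_{2d+1},\ldots,\xi_{4d}$ form a system of affine coordinates on $W$.

\emph{First suppose that $i\leq 2d$.} If $H_i(f)=H_{i+1}(f)=0$ then there is $j$ with $d\leq j\leq 2d-1$ such that $H_j(f)\neq 0$ and $H_{j+1}(f)=H_{j+2}(f)=0$. It suffices to bound the codimension of this locus for each $j$. Let $P$ be the monic polynomial of degree $j$ that is orthogonal to all polynomials of lower degree. Its coefficients are rational functions of $\xi_1,\ldots,\xi_{2j}$ with denominator $H_j(f)$. Using the basis $1,\ldots,b^{j-1},P$ we find that
\[
H_{j+1}(f)=H_j(f)\,L_f(b^jP).
\]
If this vanishes then $P$ is orthogonal to all polynomials of degree at most $j$, and $bP$ is orthogonal to all those of degree less than $j$. The basis $1,\ldots,b^{j-1},P,bP$ then gives
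\[
H_{j+2}(f)=-H_j(f)\,L_f(b^{j+1}P)^2.
\]
Our locus is thus given by $L_f(b^jP)=L_f(b^{j+1}P)=0$. These equations express $\xi_{2j+1}$ and $\xi_{2j+2}$ in terms of earlier coefficients. Both are among our coordinates on $W$, so the codimension is at least two.

\emph{Now suppose that $i\geq 2d+1$.} As a polynomial in $w$, the determinant $H_l(f_0+w/p)$ has degree at most $l$, and its homogeneous part of degree $l$ is $H_l(w/p)$. So it suffices to show that the forms $H_i(w/p)$ and $H_{i+1}(w/p)$ are non-zero and coprime. For this it is enough to find a two-dimensional subspace of $W$ on which their only common zero is the origin. We find one using Christoffel's transformation, i.e.\ multiplication by a linear polynomial.

We claim that whenever $0\leq e<4d$ there is a polynomial $w_e$ of degree $e$ such that $H_{4d-e}(w_e/p)\neq 0$. We may take $w_0=1$. Given $w_e$ with $e<4d-1$, set $l=4d-e$ and consider orthogonality with respect to $w_e/p$. The form is non-degenerate on the polynomials of degree less than $l$. Among these, the ones orthogonal to all polynomials of degree less than $l-1$ therefore form a line, spanned by some $P\neq 0$. If $H_{l-1}((b-\lambda)w_e/p)=0$ then there is $Q\neq 0$ of degree less than $l-1$ such that $(b-\lambda)Q$ lies on this line, and so $P(\lambda)=0$. Hence we may take $w_{e+1}=(b-\lambda)w_e$ for any $\lambda$ that is not a root of $P$. This proves the claim.

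Take $e=4d-i-1$ and write $L=L_{w_e/p}$. The form $L(gh)$ is non-degenerate on the polynomials of degree at most $i$. As $e\leq 2d-2$, the products $\ell w_e$ with $\deg\ell\leq 1$ form a two-dimensional subspace of $W$. If $\ell$ is a non-zero constant then $H_{i+1}(\ell w_e/p)\neq 0$. So suppose that $\deg\ell=1$ and that $H_i(\ell w_e/p)=H_{i+1}(\ell w_e/p)=0$. Then there are non-zero $Q$ and $Q'$, with $\deg Q<i$ and $\deg Q'\leq i$, such that
\[
L(\ell Qg)=0\ \text{ when }\deg g<i,\qquad L(\ell Q'g)=0\ \text{ when }\deg g\leq i.
\]
Non-degeneracy forces $\deg(\ell Q')>i$, so $\deg Q'=i$. Taking $g=Q$ in the second equation gives $L(\ell QQ')=0$. Thus $\ell Q$ is orthogonal to $Q'$ and to all polynomials of lower degree. But $\ell Q$ is non-zero and has degree at most $i$, which contradicts non-degeneracy.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
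When $m\leq 1$ we use Euclid's algorithm, so let $m\geq 2$. The determinant of $M$ lies in $k^*$ and we may assume that it is one. A linear change of the variables $z_1,\ldots,z_m$ conjugates $\varphi_M$ by a linear map, so we are free to make such changes.

Let $(p_0,q_0)$ be the first column of $M$. If $p_0$ is constant then $M$ has an invertible entry and we are done. Otherwise, after a linear change, we may name the variables $z=(z_1,\ldots,z_{m-2})$, $a$ and $b$ in such a way that $p_0$ is a constant multiple of a monic polynomial in $b$, of degree $d\geq 1$. Multiplying $M$ on the left by elementary matrices, we may assume that $p_0$ is monic and that $\deg_bq_0<d$. Set $A=k[z]$.

\emph{Prolonging the continued fraction.} Let $u=(b-1)(b-2)\cdots(b-2d)$, and let $\rho\in A[a,b]$ be the polynomial part of $uq_0/p_0$. Let $W$ be the space of polynomials in $b$ of degree less than $2d$ with constant coefficients. For $w\in W$ set
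\[
f_w=\frac{\rho}{u}+\frac{w}{u^2}=\frac{w+u\rho}{u^2}.
\]
Both $\rho/u-q_0/p_0$ and $w/u^2$ are $O(b^{-2d-1})$. Hence $M$ is a convergent of $f_w$ of degree $d$, and $H_d(\rho/u)$ is a unit of $A[a]$. If $w\in W(k)$ is coprime to $u$ then Proposition~\ref{prop:double} gives a convergent $N_w$ of $f_w$ of degree $4d$ such that
\begin{equation}\label{eq:Nw}
\varphi_{N_w}\in\EA_4(A).
\end{equation}

We regard $H_i=H_i(f_w)$ as a polynomial in $z$, $a$ and the coefficients of $w$. By Proposition~\ref{prop:generic}, when $d<i<4d-1$ the polynomials $H_i$ and $H_{i+1}$ are not both zero. We now substitute $z+\lambda a$ for $z$ throughout, where $\lambda\in k^{m-2}$ is general. This preserves everything above. As in Noether normalisation, it also ensures that each non-zero $H_i$ with $i\leq 4d$ has as its leading coefficient in $a$ a non-zero polynomial $h_i(w)$ that does not involve $z$.

\emph{Choosing the tail.} Fix a maximal ideal $\p$ of $A$, and a point $z_0$ over the algebraic closure $\bar k$ that lies above it. Consider the set of pairs $(\alpha,w)\in\bar k\times W(\bar k)$ such that
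\[
H_i(z_0,\alpha,w)=H_{i+1}(z_0,\alpha,w)=0\quad\text{for some $i$ with $d<i<4d-1$}.
\]
By Proposition~\ref{prop:generic} its fibre over each $\alpha$ has dimension at most $\dim W-2$. So its projection to $W(\bar k)$ is not Zariski dense. As $k$ is infinite we can choose $w\in W(k)$ outside this projection, such that $w$ is coprime to $u$ and no $h_i(w)$ vanishes. We fix such a $w$.

Let $S=A_\p[a]$ and $d<i<4d-1$. The ideal $(H_i,H_{i+1})$ of $S$ contains a monic polynomial in $a$, so $S/(H_i,H_{i+1})$ is a finitely generated $A_\p$-module. Its reduction modulo $\p$ is zero by our choice of $w$. By Nakayama's lemma $H_i$ and $H_{i+1}$ generate the unit ideal of $S$.

\emph{Patching.} Write $M'=M^{-1}N_w$. By Corollary~\ref{cor:mild} we have $\varphi_{M'}\in\EA_3(S_\m)$, in the coordinates $(b,x,y)$, for every maximal ideal $\m$ of $S$. The map $\varphi_{M'}$ fixes the origin, and its derivative there is the block matrix $\diag(1,M'|_{b=0})$. This lies in $\SL_3(A[a])$, which equals $\E_3(A[a])$ by Suslin's theorem. So Theorem~\ref{thm:lg} gives
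\[
\varphi_{M'}\in\EA_3(S)\subset\EA_4(A_\p).
\]
Together with \eqref{eq:Nw} this shows that $\varphi_M\in\EA_4(A_\p)$. Since $\p$ was arbitrary, Corollary~\ref{cor:lg} gives $\varphi_M\in\EA_4(A)\subset\EA_{m+2}(k)$.
\end{proof}

\section{Finite subgroups and stable tameness}\label{sec:apps}

In this section we deduce Theorems~\ref{thm:cat}~and~\ref{thm:two}.

\subsection{The space $\mathbf X_4$ is not CAT(0)}

The space $\mathbf X_n$ is the union of the $\TA_n(\C)$-translates of the set of monomial valuations, taken up to scaling, that give positive degrees to the variables. We need only two facts about it from \cite{LP}, both valid in every dimension. The group $\GL_n(\C)$ fixes the point $\nu$ given by the usual degree, and every finite subgroup of a point stabiliser is linearisable.

\begin{proof}[Proof of Theorem~\ref{thm:cat}]
Let $\omega$ be a primitive cube root of unity and set
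\begin{align*}
\sigma(a,b,x,y)&=(\omega a,\ \omega^{-1}b,\ x,\ y),\\
\iota(a,b,x,y)&=\bigl(b,\ a,\ -b^3x+(1+ab+a^2b^2)y,\ (1-ab)x+a^3y\bigr).
\end{align*}
Freudenburg~and~Moser-Jauslin \cite{FMJ} proved that these maps, of orders $3$ and $2$, generate a non-linearisable group $G\cong S_3$. The map $\sigma$ is linear. The map $\iota$ is the composition of the transposition of $a$ and $b$ with $\varphi_M$, for a matrix $M\in\GL_2(\C[a,b])$ of determinant $-1$. So $G\subset\TA_4(\C)$ by Theorem~\ref{thm:main}.

Suppose that $\TA_4(\C)$ preserves a CAT(0) metric on $\mathbf X_4$. Then $\sigma$ fixes $\nu$, and it fixes $\iota\nu$ because $\langle\sigma\rangle$ is normal in $G$. The map $\iota$ exchanges these two points. Geodesics are unique, so $G$ fixes the midpoint of the geodesic between them. Thus $G$ is linearisable, a contradiction.

For the last statement of the theorem, the cases $n\leq 3$ and $n\geq 5$ are given in \cite{LP}.
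\end{proof}

\begin{rem}
The proof shows that $\mathbf X_4$ has no invariant uniquely geodesic metric at all, complete or otherwise. Moreover, vector bundles on affine space are trivial \cite{Quillen}. So by Theorem~\ref{thm:main} and Suslin's theorem, a group that acts on the total space of an equivariant vector bundle over a representation does so by tame automorphisms. This includes Schwarz's non-linearisable actions of $O_2(\C)$ on $\C^4$ \cite{Schwarz}.
\end{rem}

\subsection{Two new variables suffice}

The argument here is a version of the doubling trick of Berson,~van~den~Essen~and~Wright \cite[Section~3]{BEW}, which compares an automorphism with its Jacobian matrix. We also use their theorem that over an Artinian $\Q$-algebra every plane automorphism with Jacobian determinant one is tame \cite[Theorem~4.3]{BEW}. As noted in Section~\ref{sec:local}, such an automorphism then lies in $\EA_2$.

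\begin{proof}[Proof of Theorem~\ref{thm:two}]
Let $R=k[t]$, where $t$ is the fixed coordinate. We regard $\varphi$ as an element of $\GA_2(R)$ in the variables $X=(X_1,X_2)$, and we may assume that its Jacobian determinant is one. Let $Z=(Z_1,Z_2)$ be the new variables. For a plane automorphism $\psi$ over any ring, set
\[
\widehat\psi_T(X,Z)=\Bigl(\psi(X),\ \frac{\psi(X+TZ)-\psi(X)}{T}\Bigr).
\]
This is polynomial in $T$. It is the conjugate of $\psi\times\psi$ by $(X,Z)\mapsto(X,X+TZ)$, so $\psi\mapsto\widehat\psi_T$ is a homomorphism. If $\psi$ is elementary then $\widehat\psi_T$ is the composition of $\psi\times\id$ with an elementary map in the variables $Z$.

Let $V=\EA_2(R[X])$, acting on the variables $Z$. This is a subgroup of $\EA_4(R)$ that is normalised by $\GA_2(R)\times\id$. It follows that
\begin{equation}\label{eq:hat}
\widehat\varepsilon_c\in(\varepsilon\times\id)V\qquad\text{for all }\varepsilon\in\EA_2(R)\text{ and }c\in R.
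\end{equation}

By Jung's theorem over $k(t)$ \cite{Jung} we have $\varphi\in\EA_2(R_f)$ for some non-zero $f\in R$. Then $\widehat\varphi_0^{\,-1}\widehat\varphi_T$ lies in $\EA_4(R_f[T])$ and is the identity at $T=0$. By Lemma~\ref{lem:dilate} there is a power $c$ of $f$ such that
\begin{equation}\label{eq:jac}
\widehat\varphi_c\in\widehat\varphi_0\,\EA_4(R)=(\varphi\times\id)\,J\,\EA_4(R),\qquad J(X,Z)=(X,D\varphi(X)Z).
\end{equation}
As $D\varphi\in\SL_2(k[t,X_1,X_2])$, Theorem~\ref{thm:main} shows that $J\in\TA_5(k)$.

The ring $R/cR$ is Artinian and elementary maps lift, so there is $\varepsilon\in\EA_2(R)$ that agrees with $\varphi$ modulo $c$. Then $\psi=\varepsilon^{-1}\varphi$ has the form $\psi(X)=X+cK(X)$ with $K\in R[X]^2$. By \eqref{eq:hat} and \eqref{eq:jac},
\[
\widehat\psi_c=\widehat\varepsilon_c^{\,-1}\widehat\varphi_c\in(\psi\times\id)\,V\,J\,\EA_4(R).
\]
On the other hand $\widehat\psi_c=(\psi\times\id)\chi$, where
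\[
\chi(X,Z)=\bigl(X,\ Z+K(X+cZ)-K(X)\bigr).
\]
Therefore $\chi\in\TA_5(k)$. Finally, the maps $\zeta(X,Z)=(X+cZ,Z)$ and $\eta(X,Z)=(X,Z+K(X))$ lie in $\EA_4(R)$, and direct substitution gives
\[
\chi=\eta^{-1}\zeta^{-1}(\psi\times\id)\,\eta\,\zeta.
\]
Hence $\psi\times\id$ is tame, and so is $\varphi\times\id$.
\end{proof}

\end{document}
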